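\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[british]{babel}
\usepackage[margin=2.6cm]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newcounter{claim}
\newenvironment{claim}{\refstepcounter{claim}\par\medskip\noindent\textit{Claim~\theclaim.} \itshape}{\par\medskip}
\newenvironment{claimproof}{\noindent\emph{Proof of claim: }}{\hfill$\diamond$\par\medskip}

\DeclareMathOperator{\la}{la}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\out}{out}
\DeclareMathOperator{\inn}{in}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\sm}{\setminus}

\begin{document}

\title{Linear arboricity up to a doubly logarithmic error}
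\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In 1980, Akiyama, Exoo and Harary conjectured that every graph of maximum degree $\Delta$ decomposes into $\lceil(\Delta+1)/2\rceil$ linear forests. How close can one get to this bound without any assumption on the graph? We show that $\Delta/2+O(\log\log\Delta)$ linear forests always suffice. This improves upon the error term $O(\sqrt{\Delta}\log^4\Delta)$ of Lang and Postle, and upon the error term $O(\log n)$ for $n$-vertex graphs of Christoph, Dragani\'c, Gir\~ao, Hurley, Michel and M\"uyesser. We derive the result from its directed analogue, which establishes the conjecture of Nakayama and P\'eroche up to the same error.
\end{abstract}

\section{Introduction}

How many subgraphs of a given simple shape are needed to partition the edges of a graph? For several shapes the answer is classical. By Vizing's theorem, a graph of maximum degree $\Delta$ splits into $\Delta+1$ matchings. By Petersen's theorem, it splits into $\lceil\Delta/2\rceil$ subgraphs of maximum degree two. The Nash-Williams theorem determines the number of forests that are needed. In each case a counting obstruction essentially decides the problem.

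Much less is known if the parts must both be acyclic and have maximum degree two. Such graphs are called \emph{linear forests}, and the least number of them that decompose $G$ is the \emph{linear arboricity} $\la(G)$. Clearly $\la(G)\ge\Delta/2$. The linear arboricity conjecture of Akiyama, Exoo and Harary~\cite{AEH} states that $\la(G)\le\lceil(\Delta+1)/2\rceil$, which would be tight for all regular graphs.

One line of research verifies the conjecture for special classes. McDiarmid and Reed~\cite{MR} did so for random regular graphs, and Gao and Shan~\cite{GS} for graphs of large minimum degree. For $G(n,p)$ the problem is closely tied to covers by Hamilton cycles. Using this connection, Glock, K\"uhn and Osthus~\cite{GKO} treated $p\ge\log^{117}n/n$, Dragani\'c, Glock, Munh\'a Correia and Sudakov~\cite{DGMS} reached $p\ge C\log n/n$, and Dragani\'c and Krivelevich~\cite{DK} completed the range.

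A second line concerns arbitrary graphs. Alon~\cite{Alon} proved that $\la(G)\le\Delta/2+o(\Delta)$. The error term was lowered to $O(\Delta^{2/3}\log^{1/3}\Delta)$ by Alon and Spencer~\cite{AS}, and to $O(\Delta^{2/3-\varepsilon})$ by Ferber, Fox and Jain~\cite{FFJ}. The following two bounds, due to Lang and Postle and to Christoph, Dragani\'c, Gir\~ao, Hurley, Michel and M\"uyesser, came next.

\begin{theorem}[\cite{LP,CDGHMM}]\label{thm:known}
Every $n$-vertex graph $G$ of maximum degree $\Delta$ satisfies $\la(G)\le\Delta/2+O(\sqrt\Delta\log^4\Delta)$ and $\la(G)\le\Delta/2+O(\log n)$.
\end{theorem}

\noindent The first bound sits at the natural limit of random partitioning, namely the standard deviation of a degree. The second uses P\'osa rotations to pass this limit, but only when $n$ is not too large in terms of $\Delta$. The same method gives the error term $O(\log\Delta)$ for the fractional relaxation of the problem~\cite{CDGHMM}. Our main result improves all of these bounds at least exponentially, and it does not involve the number of vertices.

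\begin{theorem}\label{thm:main}
Every graph $G$ of maximum degree $\Delta\ge3$ satisfies $\la(G)\le\Delta/2+O(\log\log\Delta)$.
\end{theorem}

\noindent We in fact prove a directed statement. A linear forest in a digraph is a union of vertex-disjoint directed paths, and $\la$ is defined as before. Nakayama and P\'eroche~\cite{NP} conjectured that $\Delta$-regular digraphs have linear arboricity $\Delta+1$. The complete digraphs on three and five vertices turned out to be exceptions~\cite{HLBS}, and the asymptotic version is due to Alon~\cite{Alon}.

\begin{theorem}\label{thm:directed}
Every digraph $G$ whose in-degrees and out-degrees are at most $\Delta\ge3$ satisfies $\la(G)\le\Delta+O(\log\log\Delta)$.
\end{theorem}

\noindent A graph of maximum degree $\Delta$ has an orientation with in-degrees and out-degrees at most $\lceil\Delta/2\rceil$, so Theorem~\ref{thm:main} follows from Theorem~\ref{thm:directed}. We do not settle either conjecture; the remaining loss is discussed in Section~\ref{sec:concl}.

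\section{Outline}\label{sec:outline}

We start from an idea of Alon~\cite{Alon}, which was developed further in~\cite{FFJ}. Give the vertices random labels from $\{0,\dots,p\}$, and build a linear forest from arcs which increase the label. No cycle can arise, and a typical path has length of order $p$. This loses in two ways. First, the paths are short, whereas we need an average length close to $\Delta$. Second, the degrees between the label classes fluctuate, so many vertices stay unmatched.

To deal with the first loss we iterate. Suppose the arcs available for joining the current paths form an almost $M$-regular bipartite graph. We label the paths, with $p$ a small power of $M$, and join them along increasing arcs. The arcs from label $p$ to label $0$ are kept for the next round, where the degree is of order $M/p$. After $O(\log\log\Delta)$ rounds the degree is bounded. This nested structure is in the spirit of iterative absorption~\cite{BKLO}.

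The main work is to remove the second loss: we can only afford to leave a fraction $O(1/M)$ of the path ends unmatched in a round. The fluctuation of the degrees consists of a linear and a quadratic term in the random labels. We cancel the linear term by changing a few labels, chosen so as to minimise an energy. The quadratic term can be spread along the edges by a short random walk, after which it is negligible. To convert this into Hall's condition, we show that every potential violator is close to a set with a short description, as in Karger's cut counting~\cite{Karger} and in the container method. All these estimates are local, so the local lemma applies however large the digraph is. The outcome is Lemma~\ref{lem:label}. Finally, in each round we choose the unmatched ends of all forests together, by one network flow, so that every vertex is affected $O(1)$ times.

This covers all arcs except for a digraph of maximum degree $\Delta^{1-\varepsilon}$. After a bounded number of repetitions the leftover has degree at most $\Delta^{1/20}$, and it is taken care of by an absorber which we set aside at the start.

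\section{Preliminaries}

In this section we fix notation and collect tools about matchings and random sampling.

\subsection{Notation and definitions}

Digraphs are finite and have no loops or parallel arcs, but may have cycles of length two. We write $\Delta(G)$ for the largest in-degree or out-degree of $G$. Every vertex $v$ has an \emph{out-slot} $v^+$ and an \emph{in-slot} $v^-$. We identify the arc $uv$ with the edge $u^+v^-$, so a digraph is a bipartite graph on its slots, and a linear forest is a matching which creates no directed cycle. Isolated vertices count as paths.

Let $w$ be a non-negative weighting of the edges of a bipartite graph with parts $X,Y$, and let $U\subseteq X\cup Y$. We write $w(v,U)$ for the weight of the edges between $v$ and $U$. Let $\out_w(U)$ be the weight of the edges between $U\cap X$ and $Y\sm U$, and let $\inn_w(U)$ be the weight of those between $X\sm U$ and $U\cap Y$. Put
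$$\partial_w(U)=\out_w(U)+\inn_w(U),\qquad \ex(U)=|U\cap X|-|U\cap Y|.$$
For an unweighted graph $H$, the quantities $\out_H$ and $\inn_H$ count edges.

\begin{defin}
A bipartite graph $H$ with parts $X,Y$ is \emph{$(r,t)$-Hall} if for all $U\subseteq X\cup Y$,
$$\out_H(U)\ge r\big(\ex(U)-t|U\cap X|\big)\quad\text{and}\quad\inn_H(U)\ge r\big(-\ex(U)-t|U\cap Y|\big).$$
A weighting $w$ of a bipartite graph of maximum degree at most $M$ is \emph{$(M,t)$-balanced} if all weighted degrees lie in $[0.99,1.01]$ and, for all $U$,
$$\big|\ex(U)-\out_w(U)+\inn_w(U)\big|\le M^{-0.03}\,\partial_w(U)+t|U|.$$
\end{defin}

\noindent Throughout, $C$ denotes an absolute constant which may change from line to line, and $M$ is sufficiently large. We make no attempt to optimise exponents.

\subsection{Auxiliary results about matchings and linear forests}

Recall K\H{o}nig's theorem that a bipartite multigraph of maximum degree $r$ decomposes into $r$ matchings. Recall also Haxell's theorem~\cite{Haxell}: given disjoint vertex sets of size at least $2D$ in a graph of maximum degree at most $D$, one can choose an independent set with one vertex from each. The next lemma follows an argument of Alon~\cite{Alon}.

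\begin{lemma}\label{lem:break}
Let $F_1,\dots,F_k$ be arc-disjoint digraphs with $\Delta(F_i)\le1$, all of whose cycles have length at least $8k$. Then their union decomposes into $k+1$ linear forests.
\end{lemma}
\begin{proof}
Each arc shares a vertex with fewer than $4k$ other arcs. By Haxell's theorem we can choose pairwise disjoint arcs, one from each cycle of each $F_i$. They form the additional forest.
\end{proof}

\noindent The following lemma lets us share the unmatched slots evenly among many graphs.

\begin{lemma}\label{lem:round}
Let $(H_j)$ be a finite family of bipartite graphs on sets of slots, where $H_j$ is $(r_j,t_j)$-Hall, $r_j\in\mathbb N$ and $0\le t_j\le1$. Then there are subgraphs $H_j'\subseteq H_j$ of maximum degree at most $r_j$ such that every slot $v$ satisfies
$$\sum_{j:\,v\in V(H_j)}\big(r_j-d_{H_j'}(v)\big)\le\Big\lceil\sum_{j:\,v\in V(H_j)}r_jt_j\Big\rceil .$$
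\end{lemma}
\begin{proof}
By the max-flow min-cut theorem, $H_j$ has edge weights in $[0,1]$ for which every out-slot has degree $r_j(1-t_j)$ and every in-slot has degree at most $r_j$. Form a single network as follows. Each pair $(v,j)$, with $v$ an out-slot of $H_j$, supplies $r_j$ units. It may send them along its edges in $H_j$, which have capacity $1$, to sinks $(u,j)$ of capacity $r_j$. It may also send them to a sink $v$, whose capacity is the ceiling above. There is a fractional flow, and hence an integral one. Let $a_j(v)$ be its value from $(v,j)$ to $v$. Define $a_j(u)$ for in-slots $u$ symmetrically.

It remains to find in each $H_j$ a subgraph with all degrees $d(v)$ in $[r_j-a_j(v),r_j]$. The flow criterion for such a subgraph~\cite{FF} consists of two families of inequalities, each involving the lower bounds on only one side. The two integral flows show that both families hold.
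\end{proof}

\subsection{Probabilistic tools}

We use the inequalities of Chernoff, Hoeffding and McDiarmid freely. In particular, if $Z$ is a sum of independent variables with values in $[0,b]$, then for every $H\ge1$,
\begin{equation}\label{eq:chernoff}
\mathbb P\big[\,|Z-\mathbb EZ|>0.01\,\mathbb EZ+CbH\big]\le2e^{-H}.
\end{equation}
We need the local lemma (see~\cite{AS}) for events of unbounded size.

\begin{lemma}\label{lem:lll}
Let $Q\ge10$, and consider finitely many events determined by independent variables, each event having a \emph{size} $k\in\mathbb N$. Suppose that an event of size $k$ depends on at most $kQ$ variables and has probability at most $Q^{-5k}$, and that each variable is involved in at most $Q^k$ events of size $k$. Then with positive probability none of the events occurs.
\end{lemma}
\begin{proof}
Give an event of size $k$ the weight $Q^{-3k}$. The events sharing a variable with it have total weight at most $2k/Q$, and $Q^{-5k}\le Q^{-3k}e^{-4k/Q}$. So the general local lemma applies.
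\end{proof}

\begin{lemma}\label{lem:chaos}
Let $(\omega_v)$ be independent and identically distributed. Let $|g|\le\Lambda$, and suppose $g(\omega,\omega')$ has mean zero in each argument for every value of the other. Then $Z=\sum_{v\ne v'}c_{vv'}g(\omega_v,\omega_{v'})$ satisfies $\mathbb P[\,|Z|>Cq\Lambda\|c\|_2]\le e^{-q}$ for all $q\ge2$.
\end{lemma}
\begin{proof}
For a set $S$ of indices let $Z_S$ be the sum over $v\in S$ and $v'\notin S$. Then $Z$ is four times the average of $Z_S$ over all $S$. Apply the Marcinkiewicz--Zygmund inequality, whose constant is $O(\sqrt q)$, first to the variables in $S$ and then to the others. With Minkowski's inequality this gives $\|Z_S\|_q\le Cq\Lambda\|c\|_2$. Now use Markov's inequality.
\end{proof}

\noindent The next lemma provides our short descriptions of sets.

\begin{lemma}\label{lem:finger}
Let $w$ be a weighting of a graph of maximum degree at most $M$, with all weights at most $1/N$, where $N\ge\log^2M$. Put $q=\log^2M/N$, and let $U$ be a set with $w(v,U)\le2$ for all $v$. Then there is $R\subseteq U$ with $|R|\le3q|U|$ such that $|w(v,R)/q-w(v,U)|\le0.01$ for all but at most $M^{-10}|U|$ vertices $v$.
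\end{lemma}
\begin{proof}
Put each element of $U$ into $R$ independently with probability $q$. Only the at most $M|U|$ vertices with a neighbour in $U$ can fail, and each fails with probability at most $M^{-12}$. Apply Markov's inequality twice.
\end{proof}

\noindent We now show that sampling edges from a balanced weighting preserves Hall's condition very accurately. Sampling arguments of this kind go back to Karger~\cite{Karger} and, for matchings in regular bipartite graphs, to Goel, Kapralov and Khanna~\cite{GKK}.

\begin{lemma}\label{lem:sample}
For each $j$ in a finite set $J$, let $w_j$ be an $(M,t_j)$-balanced weighting with all weights at most $1/N_j$, where $N_j\ge\sqrt M$. Let $r_j\ge M^{10^{-5}}$ satisfy $r_j^{-1/3}\le t_jN_j/10$. Suppose that each edge has positive weight for at most $M^{10}$ indices. Independently for different edges $e$, give $e$ to a random set of indices, so that $j$ receives $e$ with probability at least $r_jw_j(e)$. Let $H_j$ consist of the edges of positive $w_j$-weight received by $j$.

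Then with positive probability every $H_j$ is $(r,2.4t_j)$-Hall for all $0\le r\le(1-M^{-0.03}-r_j^{-1/3})r_j$.
\end{lemma}
\begin{proof}
Fix $j$, and write $w,t,N,H$ for the corresponding objects. Work in the support of $w$, and put $\delta=r_j^{-1/3}$. For a non-empty set $U$ let $\kappa(U)=\partial_w(U)+|U|/N$. Looking at one vertex of $U$ shows that $\kappa(U)\ge0.99$.

We first count the connected sets $U$ which contain a given vertex $v_0$ and have $\lceil\kappa(U)\rceil=k$. Take $R$ from Lemma~\ref{lem:finger}, and let $E$ be the symmetric difference of $U$ and $\{v:w(v,R)\ge q/2\}$. Apart from at most $M^{-10}|U|$ exceptions, each vertex of $E$ meets boundary edges of $U$ of total weight at least $1/3$. Hence $|E|\le Ck$, while $|R|\le Ck\log^2M$. The pair $(R,E)$ determines $U$. Each of the sets $U$ and $R\cup E$ lies within distance one of the other, so $R\cup E\cup\{v_0\}$ is connected in the fifth power of the graph. Thus there are at most $\exp(Ck\log^3M)$ such sets $U$.

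For each of them, Chernoff's inequality shows that
\begin{equation}\label{eq:cut}
\out_H(U)\ge r_j\big(\out_w(U)-\delta\kappa(U)\big),\qquad\inn_H(U)\ge r_j\big(\inn_w(U)-\delta\kappa(U)\big)
\end{equation}
fails with probability at most $2\exp(-kr_j^{1/3}/C)$. This event depends on at most $Ck M^2$ edges. By Lemma~\ref{lem:lll} with $Q=\exp(\log^4M)$, we may assume that \eqref{eq:cut} holds for all $j$ and all connected $U$. It then holds for all $U$, by summing over components.

Let $\gamma=M^{-0.03}$ and $\lambda=1-\gamma-\delta$. Then
$$\out_w(U)-\delta\partial_w(U)\ge\lambda\big((1+\gamma)\out_w(U)-(1-\gamma)\inn_w(U)\big)\ge\lambda\big(\ex(U)-t|U|\big).$$
Since $\delta/N\le t/10$, we get $\out_H(U)\ge\lambda r_j(\ex(U)-1.2t|U|)$. If $\ex(U)\ge0$ then $|U|\le2|U\cap X|$, and the first Hall inequality follows. If $\ex(U)<0$ it is trivial. The second inequality is symmetric.
\end{proof}

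\section{Labelling the paths}\label{sec:label}

In this section we prove our key lemma, which describes one round of the process. The units in the following definition will be the paths built so far.

\begin{defin}
An \emph{$M$-instance} is a bipartite graph with parts $X,Y$ and all degrees in $[M-50,M]$, together with a partition of its vertices, called slots, into \emph{units}. Each unit has at most one slot in each part.
\end{defin}

Let $100\le p\le M^{0.001}$ be an integer. On the set of \emph{labels} $\{0,\dots,p\}$, add up the following weighted directed cycles:
\begin{itemize}[itemsep=0pt]
\item the cycle $0\to1\to\dots\to p\to0$, with weight $p$;
\item the triangles $0\to i\to p\to0$ for $0<i<p$, and the cycle $0\to p\to0$, each with weight $1$.
\end{itemize}
Divide by $p^2+4p-1$. We obtain a probability distribution $\phi$ on pairs of labels whose two marginals agree. Call this marginal $\pi$, and put
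$$\rho=\pi(0)=\pi(p)\in[1/p,2/p],\qquad W(i,j)=\frac{\phi(i,j)}{\pi(i)\pi(j)}.$$
Then $W$ has $\pi$-mean one in each argument, $W\le2p$, and $W(p,0)=1/\rho$. Apart from the pair $(p,0)$, we have $W(i,j)>0$ only if $i<j$. Moreover,
\begin{equation}\label{eq:hub}
W(0,j)\ge1/4\ \text{ for all }j>0,\qquad W(i,p)\ge1/4\ \text{ for all }i<p.
\end{equation}

Let $\zeta=M^{-0.2}$. A random \emph{mark} consists of a label with distribution $\pi$ and possibly a \emph{flag}, which is $+$ or $-$. Exactly four marks carry a flag, namely $(p,+)$, $(1,+)$, $(0,-)$ and $(1,-)$, and each has probability $\zeta/2$. We give all units independent marks, and slots inherit the mark of their unit. A \emph{relabelling} may exchange the labels $1$ and $p$ on units with flag $+$, and the labels $1$ and $0$ on units with flag $-$. A unit is \emph{high} if it has label $p$ or flag $+$, and \emph{low} if it has label $0$ or flag $-$. Each of these events has probability $\rho'=\rho+\zeta/2$ and is unaffected by relabelling.

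After a relabelling, let $X'$ be the set of slots in $X$ with label $p$, and $Y'$ the set of slots in $Y$ with label $0$. Give an edge $xy$ the weight $W(i,j)/M$, where $i$ and $j$ are the labels of $x\in X$ and $y\in Y$. The restriction to $X'\cup Y'$ is the \emph{inner weighting}, and the restriction to the other slots is the \emph{outer weighting}. Every edge of positive outer weight increases the label.

We need a variant for the first round, where the instances are $m\le p^{1.2}$ copies of a single instance, marked independently. Let $\xi_j(x)$ be the indicator that $x$ is high in copy $j$, minus $\rho'$. Let $\eta_j(y)$ be the indicator that $y$ is low in copy $j$, minus $\rho'$. For a fixed $c\in[0,1]$ put
\begin{equation}\label{eq:f}
f_i(xy)=1-c\sum_{j\ne i}\xi_j(x)\eta_j(y).
\end{equation}

\begin{lemma}\label{lem:label}
Consider finitely many $M$-instances with independent marks. Let $\cB$ be a family of events, each of probability at most $M^{-5000}$ and depending on at most $M^{10}$ marks, such that every mark is involved in at most $M^{10}$ of them. Then there are marks avoiding $\cB$, and a relabelling, such that in every instance
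\begin{enumerate}[label=\rm(\alph*),itemsep=0pt]
\item the inner weighting is $(M,20/(\rho M))$-balanced, and
\item the outer weighting is $(M,100/M)$-balanced.
\end{enumerate}
In the case of $m\le p^{1.2}$ copies, if avoiding $\cB$ implies $1/2\le f_i\le2$ for all $i$, then we can instead require {\rm(b)} for the outer weighting of copy $i$ multiplied by $f_i$.
\end{lemma}

\begin{proof}
Delete the edges inside units, which have weight zero in any case. All degrees are then at least $M-51$, and the neighbours of a slot lie in distinct units other than its own. Let $\omega_v$ be the mark of $v$. In the case of copies, let $\omega_v$ be the vector of all its $m$ marks, regarded as one variable. In both cases $\omega_v$ takes at most $\exp(M^{0.002})-1$ values.

Fix an instance and one of its two weightings $w$, extended by zero to all edges. Let $V_w$ be the set of slots on which $w$ is defined. Write $w(xy)=g(\omega_x,\omega_y)/M$. The mean of $g$ over its second argument is $\alpha(\omega_x)$, the indicator of $x\in V_w$. Its mean over the first argument is $\beta(\omega_y)$, the indicator of $y\in V_w$. This remains true with the factor $f_i$, because $\xi_j$ and $\eta_j$ are centred and independent of copy $i$. Let $\kappa\in\{\rho,1-\rho\}$ be the common mean of $\alpha$ and $\beta$, and put
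$$g_2(\omega,\omega')=g(\omega,\omega')-\alpha(\omega)-\beta(\omega')+\kappa.$$
Then $g_2$ has mean zero in each argument, and $|g_2|\le\Lambda:=M^{0.003}$. Define the vector $e$ on $X\cup Y$ by
$$\langle e,\varphi\rangle=\frac1M\sum_{xy}g_2(\omega_x,\omega_y)\big(\varphi(x)-\varphi(y)\big)\qquad\text{for all }\varphi,$$
where the sum is over all edges and the initial marks are used. Let $e'$ be the same vector after relabelling.

Let $A$ be the adjacency matrix and $L$ the Laplacian of the instance, both divided by $M$. Put $P=I-L/2$ and $\tau=\lceil M^{0.01}\rceil$. For a set $\Phi$ of slots, let $\partial\Phi$ be the number of edges with exactly one end in $\Phi$, divided by $M$. For a set $R$ of slots put
$$\Phi(R)=\{v:|N(v)\cap R|\ge\tfrac12\log^2M\},\qquad H(R)=|R|\log^2M.$$

\begin{claim}\label{cl:marks}
The marks can be chosen to avoid $\cB$ so that the following hold for every instance and both weightings.
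\begin{enumerate}[label=\rm(P\arabic*),itemsep=2pt]
\item For each slot $v$, the number of its neighbours with any given label and flag is within $M^{0.55}$ of its expectation. Also $|e(v)|\le M^{-0.4}$, even if the label of $v$ is changed.
\item $\|P^\tau e\|_\infty\le1/M$.
\item For every set $R$, with $\Phi=\Phi(R)$ and $H=H(R)$:
\begin{enumerate}[label=\rm(\roman*),itemsep=0pt]
\item at least $0.99\zeta|\Phi\cap X|-CH$ slots of $\Phi\cap X$ have flag $+$, and likewise for $Y$ and flag $-$;
\item at least $M(\rho^2\partial\Phi/10-CH)$ boundary edges $xy$ of $\Phi$ have unflagged ends with labels $(0,p)$, and the same holds for the labels $(p,0)$;
\item every relabelling satisfies $|\langle e'-e,\one_\Phi\rangle|\le M^{-0.04}(\partial\Phi+H)$.
\end{enumerate}
\end{enumerate}
\end{claim}
\begin{claimproof}
We apply Lemma~\ref{lem:lll} with $Q=M^{1000}$. The events of $\cB$ get size one. So do the failures of (P1), which have probability at most $\exp(-M^{0.05})$ by Hoeffding's inequality.

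\smallskip\noindent\emph{Property {\rm(P2)}.} The matrix $P$ is symmetric and stochastic, with spectrum in $[0,1]$. Its diagonal entries are at most $2/3$, and its other entries are at most $1/(2M)$. Conditioning on the last step in which the walk moves gives $P^\tau(v,v)\le2/M$. Let $\psi=P^\tau\one_v$. Since $\lambda^\tau(1-\lambda)\le1/\tau$ on $[0,1]$,
$$\langle\psi,L\psi\rangle=2\langle\one_v,P^{2\tau}(I-P)\one_v\rangle\le\frac4{\tau M}.$$
We must bound $\langle e,\psi\rangle$. Let $j_0=\lceil60\log_2M\rceil$. Let $\psi_0$ be the restriction of $\psi$ to the slots where $\psi>2^{-j_0}$. For $j\ge j_0$, let $\psi_j$ be its restriction to the $n_j$ slots where $2^{-j-1}<\psi\le2^{-j}$.

As $\|\psi-\psi_0\|_2^2\le M^{-60}$, we have $\langle\psi_0,L\psi_0\rangle\le9/(\tau M)$. So the coefficients $(\psi_0(x)-\psi_0(y))/M$ have $\ell_2$-norm at most $3/(M\sqrt\tau)$. By Lemma~\ref{lem:chaos}, $|\langle e,\psi_0\rangle|\le1/(2M)$ fails with probability at most $\exp(-\log^2M)$. This event gets size one. It depends on at most $M^{62}$ variables, and by the symmetry of $P$ each variable is involved in at most $M^{63}$ such events.

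For $j\ge j_0$, the sum $\langle e,\psi_j\rangle$ has mean zero and depends on at most $2Mn_j$ variables, each of which changes it by at most $4\Lambda2^{-j}$. By McDiarmid's inequality,
$$|\langle e,\psi_j\rangle|\le M^{-2}\big(n_j2^{-j}+j^{-2}\big)$$
fails with probability at most $2\exp(-M^{-6}(n_j+2^j/j^2))$. Give this event the size $k=\lceil M^{-50}(n_j+2^j/j^2)\rceil$. A variable is involved in at most $2^jM^2$ events with index $j$, and size $k$ forces $2^j\le(kM^{50})^2$. So the conditions of Lemma~\ref{lem:lll} are met. Since $\sum_jn_j2^{-j}\le2$, these bounds together give (P2).

\smallskip\noindent\emph{Property {\rm(P3)}.} Split $R$ into its components in the fourth power of the instance. The corresponding sets $\Phi$ are disjoint, and so are their boundary edges. All three statements are additive, so we may assume that $R$ is connected in this power. Each statement will follow from events which have size $k=|R|$, fail with probability at most $Ce^{-H}$, and depend only on marks within distance two of $R$. A variable is involved in at most $M^{20k}$ such events, as required.

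Part (i) is immediate from \eqref{eq:chernoff}. For (ii), partition the units into two classes so that at least a quarter of the boundary edges $xy$ have $x$ in the first class and $y$ in the second. Reveal the marks in the first class, then in the second, and apply \eqref{eq:chernoff} each time.

For (iii), let $\ell(z)$ be the number of boundary edges at the unit $z$, divided by $M$. Call $z$ \emph{thin} if $\ell(z)\le M^{-0.05}$, and \emph{thick} otherwise. By \eqref{eq:chernoff} we may require that the sum of $\ell$ over the thin flagged units is at most $6\zeta\,\partial\Phi+CM^{-0.05}H$. Relabelling these units changes $\langle e,\one_\Phi\rangle$ by at most $2\Lambda$ times this amount, whatever the other marks are.

There are $n_0\le2M^{0.05}\partial\Phi$ thick units. Fix a set $\Theta$ of thick units in which every slot has at most $3\zeta M$ neighbours, and fix any marks on $\Theta$. Consider the contribution to $\langle e,\one_\Phi\rangle$ of the edges with exactly one end in $\Theta$. It is a sum of independent centred terms, one for each unit $z$ outside $\Theta$. These terms are bounded by $\Lambda c_z$, where $c_z\le6\zeta$ and $\sum_zc_z\le2n_0$. There are at most $\exp(n_0M^{0.002})$ choices for $\Theta$ and its marks. So by Hoeffding's inequality we may require that, for all of them, this contribution has absolute value at most
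$$C\Lambda\sqrt{\zeta n_0\big(n_0M^{0.002}+H\big)}\le CM^{-0.046}(\partial\Phi+H).$$
By (P1), we can take $\Theta$ to be the set of thick flagged units, with either the old or the new marks. The edges with both ends in $\Theta$ contribute at most $3\Lambda\zeta n_0$. Relabelling first the thick and then the thin units now gives (iii).
\end{claimproof}

Fix such marks. Since $\|(I-P)\one_\Phi\|_1\le\partial\Phi$ and $\|P^te\|_\infty\le\|e\|_\infty$, every set $\Phi$ satisfies
\begin{equation}\label{eq:second}
|\langle e,\one_\Phi\rangle|=\Big|\langle P^\tau e,\one_\Phi\rangle+\sum_{t<\tau}\langle P^te,(I-P)\one_\Phi\rangle\Big|\le\frac{|\Phi|}M+M^{-0.38}\partial\Phi.
\end{equation}
This controls the quadratic term. We next choose the relabelling so as to cancel the linear term. Put $a^+=\one_{X'}-\rho\one_X$ and $a^-=\one_{Y'}-\rho\one_Y$.

\begin{claim}\label{cl:flip}
There is a relabelling such that $|\langle Aa^\pm,\one_\Phi\rangle|\le M^{-0.1}\partial\Phi+|\Phi|/M$ for every set $\Phi$.
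\end{claim}
\begin{claimproof}
The vector $a^+$ depends only on the choices at flag $+$, and $a^-$ only on those at flag $-$. By symmetry it suffices to treat $a^+$. Let $Z$ be the set of slots in $X$ with flag $+$. Write $a^+=b+\sigma/2$, where $\sigma$ is $\pm1$ on $Z$ and zero elsewhere, and $b$ does not depend on the relabelling. The entries of $b$ have mean zero, so (P1) gives $\|Ab\|_\infty\le M^{-0.4}$ and $\|Aa^+\|_\infty\le\zeta$.

Let $\gamma=M^{-0.1}$. Choose $\sigma$, and a flow which sends at most $\gamma/M$ along each edge in either direction, so as to minimise $\|h\|_2$, where $h(v)$ is $(Aa^+)(v)$ minus the net flow out of $v$. It suffices to prove that $t:=\|h\|_\infty\le1/M$. Suppose not. We assume that $h$ attains the value $t$; the case of $-t$ is the same with all signs reversed.

Let $S=\{v:h(v)=t\}$ and $T=S\cap Y$. By minimality, every edge leaving $S$ carries flow $\gamma/M$ out of $S$. Hence
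\begin{equation}\label{eq:plateau}
0<t|S|=\langle Aa^+,\one_T\rangle-\gamma\,\partial S.
\end{equation}
In particular $T\ne\emptyset$ and $\partial S\le\zeta|T|/\gamma=M^{-0.1}|T|$. Counting the edges at $T$ shows that at least $0.99|T|$ slots have at least $0.95M$ neighbours in $T$.

Call a slot \emph{interior} if it has at least $0.85M$ neighbours in $T$. Apply Lemma~\ref{lem:finger} to $T$, with all weights equal to $1/(1.8M)$. We get a set $R$ with $H(R)\le M^{-0.9}|T|$, such that $|\Phi(R)|\ge0.98|T|$ and all but at most $M^{-10}|T|$ slots of $\Phi(R)$ are interior. By (P3)(i), at least $0.95\zeta|T|$ slots of $Z$ are interior.

An interior slot $z$ satisfies $(Ah)(z)\ge0.7t$. If $z\in Z$ and $\sigma(z)=1$, then changing $\sigma(z)$ would change $\|h\|_2^2$ by at most $-2(Ah)(z)+1/M<0$. So $\sigma=-1$ on all interior slots of $Z$. These slots send at least $0.8\zeta M|T|$ edges to $T$, while all of $Z$ sends at most $1.01\zeta M|T|$ edges by (P1). Therefore
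$$\langle Aa^+,\one_T\rangle\le\big(M^{-0.4}+\tfrac12(0.21-0.8)\zeta\big)|T|<0,$$
contradicting \eqref{eq:plateau}.
\end{claimproof}

Fix this relabelling. Let $s(x)=1-w(x,Y)$ for $x\in X\cap V_w$, let $s(y)=w(y,X)-1$ for $y\in Y\cap V_w$, and let $s=0$ outside $V_w$. For $U\subseteq V_w$ we have
$$\langle s,\one_U\rangle=\ex(U)-\out_w(U)+\inn_w(U),$$
so this is the quantity to be bounded. Substituting $g=\alpha+\beta-\kappa+g_2$ gives
\begin{equation}\label{eq:s}
s=s_0\pm(Aa^+-Aa^-)-e',
\end{equation}
where $s_0$ is supported on $V_w$ and $\|s_0\|_\infty\le51/M$. By (P1), $\|e'\|_\infty\le M^{-0.4}+6\Lambda\zeta$, and hence $\|s\|_\infty\le M^{-0.19}$. In particular, all weighted degrees lie in $[0.99,1.01]$.

Fix $U\subseteq V_w$, and put $\Xi=\partial_w(U)+|U|/M$. We approximate $U$ by a set of the form $\Phi(R)$. For the inner weighting let $V_0=V_w$. For the outer weighting let $V_0$ consist of the slots in $X$ with label $0$ and the slots in $Y$ with label $p$. Every slot has $(1\pm0.01)\rho M$ neighbours in $V_0$. By \eqref{eq:hub}, every edge between $V_w$ and $V_0$ has $w$-weight at least $1/(8M)$.

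Apply Lemma~\ref{lem:finger} to $U\cap V_0$, with all weights equal to $1/(\rho M)$. We obtain $R$ with $|R|\le3|U|\log^2M/(\rho M)$. Let $\Phi=\Phi(R)$ and $H=H(R)$, and let $E$ be the symmetric difference of $U$ and $\Phi\cap V_w$. Apart from at most $M^{-10}|U|$ exceptions, each slot of $E$ is joined to $V_0$ by at least $0.39\rho M$ boundary edges of $U$. Thus
$$|E|\le50p\,\partial_w(U)+M^{-10}|U|.$$
By (P3)(ii), at least $M(\rho^2\partial\Phi/10-CH)$ boundary edges of $\Phi$ have $w$-weight at least $1/(8M)$. Each of them is a boundary edge of $U$ or meets $E$. So $\rho^2\partial\Phi/10-CH\le8\,\partial_w(U)+|E|$. As $p\le M^{0.001}$, we conclude that
\begin{equation}\label{eq:small}
|E|,\ H,\ \partial\Phi\ \le\ M^{0.005}\,\Xi.
\end{equation}
Counting the edges at $R$ gives $|\Phi|\le6|U|/\rho$. For the outer weighting, each slot of $R$ has at most $1.01\rho M$ neighbours outside $V_w$. So in that case $|\Phi\sm V_w|\le7|U|$, and $|\Phi|\le8|U|+|E|$.

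Finally, $|\langle s,\one_U-\one_\Phi\rangle|\le M^{-0.19}|E|$. We bound $\langle s,\one_\Phi\rangle$ through \eqref{eq:s}, using Claim~\ref{cl:flip}, \eqref{eq:second} and (P3)(iii). With \eqref{eq:small} this yields
$$|\langle s,\one_U\rangle|\le\tfrac12M^{-0.03}\,\Xi+\frac{51|U|+3|\Phi|}M.$$
The two bounds on $|\Phi|$ now give (a) and (b).
\end{proof}

\section{Proof of Theorem~\ref{thm:directed}}

We first construct the absorber, then cover most arcs by iterating Lemma~\ref{lem:label}, and finally combine the two.

\subsection{Setting aside an absorber}

\begin{lemma}\label{lem:absorb}
Let $G$ be a $\Delta$-regular digraph with $\Delta$ large, and let $r=\lfloor\Delta^{1/4}\rfloor$. There is $R\subseteq G$, with all in-degrees and out-degrees in $[r-1,r+1]$, which has the following property. If $O\subseteq G-E(R)$ and $\Delta(O)\le d$, where $1\le d\le\Delta^{1/20}$, then $\la(R\cup O)\le r+d+4$.
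\end{lemma}
\begin{proof}
Give the vertices independent uniform labels in $\mathbb Z_{10r}$, and keep the arcs which increase the label by one. By Chernoff's inequality and the local lemma, we may assume that every slot keeps $(1\pm1/r)\Delta/(10r)$ arcs. Giving these arcs the weight $10r^2/\Delta$ produces degrees in $[r-1,r+1]$. By flow integrality they contain a digraph $R$ with degrees in this range. Every cycle of $R$ has length at least $10r$.

Let $O$ be given. Add \emph{virtual} arcs, allowing loops and parallel arcs, to make it $d$-regular. By K\H{o}nig's theorem it splits into $d$ permutations. Reserve three colours for each permutation, so that there are $k=3d$ colours. Cut the cycles of each permutation into groups of two or three consecutive arcs, with each loop forming a group of its own. Independently for each group, colour its arcs by a random injection into the three reserved colours.

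Let $O_j$ be the class of colour $j$. It consists of paths and virtual loops, and each slot is left free by $O_j$ with probability $2/3$. By McDiarmid's inequality and the local lemma, we may assume that for each $j$ every slot has $2r/3\pm r^{0.6}$ free neighbours in $R$.

Now give each path of each $O_j$, including the trivial ones, a uniform \emph{level} in $\mathbb Z_{8k}$. Also give each arc of $R$ a uniform colour. Let $H_j$ be the bipartite graph, on the slots left free by $O_j$, formed by the arcs of $R$ which have colour $j$ and increase the level by one. We have $r/k^4\ge\Delta^{1/20}/C$. So, by Chernoff's inequality and the local lemma, we may assume that all degrees in all $H_j$ are $(1\pm\frac1{2k})\,r/(12k^2)$. Then each $H_j$ is $(1,1/k)$-Hall. Lemma~\ref{lem:round} gives matchings in the $H_j$ such that each slot is left unmatched in at most one colour.

Add the $j$th matching to $O_j$ and delete the virtual arcs. Because of the levels, every cycle that remains has length at least $8k$. By Lemma~\ref{lem:break}, we can cover these arcs with $3d+1$ linear forests. Each slot is free in $2d$ colours, so the unused part of $R$ has maximum degree at most $r-2d+2$. By K\H{o}nig's theorem and Lemma~\ref{lem:break}, it decomposes into $r-2d+3$ linear forests.
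\end{proof}

\subsection{Covering most of the arcs}

\begin{prop}\label{prop:most}
Let $G$ be a $D$-regular digraph with $D$ large. Then $G$ contains $k\ge D-D^{1-10^{-5}}$ arc-disjoint linear forests such that every slot is unused in at most $C\log\log D$ of them.
\end{prop}

\begin{proof}
We refer to the indices of the forests as colours. A \emph{state} with parameters $(M,\nu,\mu)$, where $\nu\ge M$, consists of arc-disjoint linear forests $F_a$ and $M$-instances $B_a\subseteq G$, one for each colour $a$, with the following properties.
\begin{itemize}[itemsep=0pt]
\item The slots of $B_a$, called \emph{active} for $a$, are unused by $F_a$. Two of them form a unit exactly if they lie on the same path of $F_a$.
\item No arc of any $B_a$ lies in any of the forests.
\item Each slot is active for at most $\nu$ colours, and each arc lies in at most $\mu$ of the $B_a$.
\end{itemize}
A slot is \emph{lost} for $a$ if it is unused by $F_a$ and not active for $a$. Put $p_0=\lfloor D^{0.001}\rfloor$ and $K=10^{10}$.

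\medskip\noindent\textbf{The first round}\medskip

\noindent Regard $G$ as a $D$-instance whose units are its vertices, and take $m=\lfloor p_0^{1.2}\rfloor$ copies of it. Apply Lemma~\ref{lem:label} with $p=p_0$ and with $c=1/(3K)$ in \eqref{eq:f}. We choose $\cB$ so that avoiding it guarantees the following.
\begin{itemize}[itemsep=0pt]
\item Each vertex is high in at most $3m\rho$ copies, low in at most $3m\rho$ copies, and flagged in at most $K$ copies.
\item For each arc $xy$, there are at most $K$ copies in which $x$ is high and $y$ is low.
\item For each arc, the sum over all copies of the values of $W$ at its initial labels is at most $(1+p^{-0.05})m$.
\end{itemize}
These events are likely enough. Indeed, the two counts bounded by $K$ are binomial with mean at most $p^{-0.7}$, and the other bounds fail with probability $\exp(-\Omega(p^{0.1}))$ by Chernoff's inequality.

The first two conditions show that $f_i(xy)$ differs by at most $p^{-0.7}$ from $1-cn_i$, where $n_i\le K$ counts the copies $j\ne i$ in which $x$ is high and $y$ is low. Hence $1/2\le f_i\le2$, and the last part of Lemma~\ref{lem:label} applies. Let $w_i$ be the resulting outer weighting of copy $i$, including the factor $f_i$.

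Suppose that an arc $e$ has positive inner weight in $n(e)\le K$ copies. These differ from every copy $i$ with $w_i(e)>0$, so for such $i$ we have $f_i(e)\le1-cn(e)+p^{-0.7}$. Relabelling adds at most $4pK$ to the sum in the third condition. With $r^+=(1-p^{-0.04})D/m$, we therefore get
$$\sum_ir^+w_i(e)\le1-cn(e).$$
So we can give each arc to at most one weighting at random, in such a way that $w_i$ receives $e$ with probability $r^+w_i(e)$, and each inner weighting containing $e$ receives it with probability $c$.

Apply Lemma~\ref{lem:sample}, with $(r_j,N_j)=(r^+,D/(4p))$ for the outer weightings and $(c\rho D,\rho D)$ for the inner ones. Put
$$r=\lfloor(1-p^{-0.03})D/m\rfloor,\qquad M_1=\lfloor c\rho D/2\rfloor.$$
We obtain arc-disjoint graphs, of which the outer ones are $(r,240/D)$-Hall and the inner ones are $(M_1,48/(\rho D))$-Hall. Apply Lemma~\ref{lem:round} to all outer graphs together, and split each resulting subgraph into $r$ matchings. These $k=mr\ge D-D^{1-10^{-5}}$ matchings are our initial forests $F_a$. They are acyclic, since their arcs increase the label.

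Next apply Lemma~\ref{lem:round} to each inner graph separately. This gives a subgraph with all degrees in $[M_1-50,M_1]$, which serves as $B_a$ for all $r$ colours of that copy. We have reached a state with
$$M=M_1,\qquad\nu=3\rho D=O(M),\qquad\mu=r\le p_0^{-0.19}M.$$
Each slot is lost for at most $240$ colours.

\medskip\noindent\textbf{The later rounds}\medskip

\noindent Given a state, choose $p$ and apply Lemma~\ref{lem:label} to the instances $B_a$. We always put into $\cB$ the events that an out-slot is high, or an in-slot is low, for more than
$$\nu'=(1+M^{-0.02})\rho\nu$$
colours. By Chernoff's inequality these events are sufficiently unlikely. We then distribute the arcs among the weightings, so that an arc received by an outer weighting is received by no other weighting. In Lemma~\ref{lem:sample} we take $N_j=M/(4p)$ for outer weightings and $N_j=\rho M$ for inner ones. It will give outer graphs which are $(1,240/M)$-Hall, and inner graphs which are $(M',48/(\rho M))$-Hall for some integer $M'\le\rho M$.

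Apply Lemma~\ref{lem:round} to all outer graphs together, and add the resulting matchings to the forests. The new arcs go from paths of smaller label to paths of larger label, so no cycle is created. Each slot becomes lost for at most $\lceil240\nu/M\rceil$ further colours. Applying Lemma~\ref{lem:round} to each inner graph gives the new $M'$-instances, and each slot is active for at most $\nu'$ colours. It remains to specify $p$, $M'$ and the distribution of the arcs.

\smallskip\noindent\emph{Rounds with shared arcs.} As long as $\mu>1$, take $p=\lfloor p_0^{0.01}\rfloor$. We will see that $M\ge D^{0.3}$ and $\mu\le p_0^{-0.19}M$ in all these rounds. Give an arc $e$ to the outer weighting $w$ with probability $p_0^{0.1}w(e)$. These probabilities sum to at most $\mu p_0^{0.1}\cdot2p/M\le1/2$, so $e$ is \emph{kept}, that is, given to no outer weighting, with probability at least $1/2$. The parameter $r_j=p_0^{0.1}$ satisfies the conditions of Lemma~\ref{lem:sample}.

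If $\mu>K$, give each kept arc to all inner weightings containing it. For these we take $r_j=\rho M/2$ and $M'=\lfloor\rho M/3\rfloor$. Put $\mu'=\max(\rho^{3/2}\mu,K)$, and add to $\cB$ the events that an arc $xy$ has $x$ high and $y$ low in more than $\mu'$ of the instances containing it. Such an event has probability at most $(C\rho^{1/2})^K\le M^{-5000}$. The new state then has parameter $\mu'$.

If $\mu\le K$, give each kept arc to at most one inner weighting, each one containing it being chosen with probability $1/K$. Now $r_j=\rho M/(2K)$ and $M'=\lfloor\rho M/(3K)\rfloor$, and the new state has $\mu'=1$.

Until $\mu$ reaches $K$, a round multiplies it by $\rho^{3/2}$, while it multiplies $M$ by $\Theta(\rho)$. Since $\rho$ is of order $D^{-10^{-5}}$ and initially $\mu\le D$, there are only $O(1)$ such rounds, and the two stated bounds on $M$ and $\mu$ hold throughout. At the end we still have $\nu=O(M)$.

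\smallskip\noindent\emph{Rounds with private arcs.} Once $\mu=1$, take $p=\lfloor M^{0.001}\rfloor$, and give each arc to the unique weighting, if any, in which it has positive weight. We can take $r_j=M/(4p)$ for the outer weightings and $r_j=\rho M$ for the inner ones, so that
$$M'=\lfloor(1-M^{-0.02})\rho M\rfloor.$$
We continue as long as $M\ge M_0$, where $M_0$ is a large constant. Since $M'\le2M/p$, there are $O(\log\log D)$ such rounds. Each of them multiplies $\nu/M$ by at most $1+3M^{-0.02}$, and the product of these factors is at most $2$. Hence $\nu=O(M)$ throughout.

\smallskip
In every round, each slot thus becomes lost for $O(1)$ colours. When we stop, each slot is active for $O(M_0)=O(1)$ colours. This proves the proposition.
\end{proof}

\subsection{Completing the decomposition}

Every digraph $G$ with $\Delta(G)\le D$ is contained in a $D$-regular digraph. To see this, take $G$ together with a reversed copy, in which $v$ corresponds to $v'$. Add the arc $vv'$ whenever $v$ has out-degree less than $D$, add the arc $v'v$ whenever $v$ has in-degree less than $D$, and repeat. Also, K\H{o}nig's theorem gives $\la(G)\le2\Delta(G)$. So in proving Theorem~\ref{thm:directed} we may assume that $G$ is $\Delta$-regular and that $\Delta$ is large.

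Set aside the absorber $R$ from Lemma~\ref{lem:absorb}. The remaining digraph has maximum degree at most $D_0=\Delta-r+1$. Suppose that the uncovered part of $G-E(R)$ has maximum degree at most $D_i>\Delta^{1/20}$. Embed it in a $D_i$-regular digraph, apply Proposition~\ref{prop:most}, and restrict the $k_i$ resulting forests to the original arcs. What remains has maximum degree at most
$$D_{i+1}=D_i-k_i+\lceil C\log\log D_i\rceil\le D_i^{1-10^{-6}}.$$
After $s=O(1)$ steps we have $D_s\le\Delta^{1/20}$. By Lemma~\ref{lem:absorb}, the remainder together with $R$ decomposes into $r+D_s+4$ linear forests. Altogether we have used
$$\sum_{i<s}k_i+D_s+r+4\le D_0+r+4+O(\log\log\Delta)=\Delta+O(\log\log\Delta)$$
linear forests, as required. \qed

\section{Concluding remarks}\label{sec:concl}

We have proved the linear arboricity conjecture and its directed version up to an additive error of $O(\log\log\Delta)$, for graphs and digraphs of any order. The obvious next goal is a constant error. In our proof the error is simply the number of rounds, each of which costs $O(1)$ forests. This cost comes from the term $|\Phi|/M$ in Claim~\ref{cl:flip}, which cannot be avoided in that form: in a complete bipartite component with parts of size $M$, a label class cannot be made to have the non-integral size $\rho M$. To do better, one could try to let the rounding errors of different rounds cancel, or to reduce the degree by more than a polynomial factor in one round.

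Our argument never uses that an undirected path can be traversed in both directions, whereas this is the source of the rotations in~\cite{CDGHMM}. It would be interesting to know whether the two methods can be combined.

Finally, Lemmas~\ref{lem:sample} and~\ref{lem:label} preserve Hall's condition with only a bounded loss in the degrees, and they assume no expansion. They may be useful for other decomposition problems in arbitrary regular graphs. One candidate is the decomposition into regular bipartite spanning subgraphs, which was studied for pseudorandom graphs by Ferber, Frederickson, Mao, Yepremyan and Zhu~\cite{FFMYZ}.

\begin{thebibliography}{99}
\small
\bibitem{AEH} J. Akiyama, G. Exoo and F. Harary, Covering and packing in graphs III: Cyclic and acyclic invariants, \emph{Math. Slovaca} 30 (1980), 405--417.
\bibitem{Alon} N. Alon, The linear arboricity of graphs, \emph{Israel J. Math.} 62 (1988), 311--325.
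\bibitem{AS} N. Alon and J. H. Spencer, \emph{The Probabilistic Method}, 4th edition, Wiley, 2016.
\bibitem{BKLO} B. Barber, D. K\"uhn, A. Lo and D. Osthus, Edge-decompositions of graphs with high minimum degree, \emph{Adv. Math.} 288 (2016), 337--385.
\bibitem{CDGHMM} M. Christoph, N. Dragani\'c, A. Gir\~ao, E. Hurley, L. Michel and A. M\"uyesser, New bounds for linear arboricity and related problems, arXiv:2507.20500.
\bibitem{DGMS} N. Dragani\'c, S. Glock, D. Munh\'a Correia and B. Sudakov, Optimal Hamilton covers and linear arboricity for random graphs, arXiv:2310.11580.
\bibitem{DK} N. Dragani\'c and M. Krivelevich, Efficient Hamilton covers and linear arboricity of random graphs, arXiv:2607.14881.
\bibitem{FFJ} A. Ferber, J. Fox and V. Jain, Towards the linear arboricity conjecture, \emph{J. Combin. Theory Ser. B} 142 (2020), 56--79.
\bibitem{FFMYZ} A. Ferber, B. Frederickson, D. Mao, L. Yepremyan and Y. Zhu, Regular bipartite decompositions of pseudorandom graphs, arXiv:2410.12981.
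\bibitem{FF} L. R. Ford and D. R. Fulkerson, \emph{Flows in Networks}, Princeton University Press, 1962.
\bibitem{GS} Y. Gao and S. Shan, Linear arboricity of graphs with large minimum degree, arXiv:2405.18494.
\bibitem{GKO} S. Glock, D. K\"uhn and D. Osthus, Optimal path and cycle decompositions of dense quasirandom graphs, \emph{J. Combin. Theory Ser. B} 118 (2016), 88--108.
\bibitem{GKK} A. Goel, M. Kapralov and S. Khanna, Perfect matchings via uniform sampling in regular bipartite graphs, \emph{ACM Trans. Algorithms} 6 (2010).
\bibitem{Haxell} P. E. Haxell, A note on vertex list colouring, \emph{Combin. Probab. Comput.} 10 (2001), 345--347.
\bibitem{HLBS} W. He, H. Li, Y. Bai and Q. Sun, Linear arboricity of regular digraphs, \emph{Acta Math. Sin. (Engl. Ser.)} 33 (2017), 501--508.
\bibitem{Karger} D. R. Karger, Random sampling in cut, flow, and network design problems, \emph{Math. Oper. Res.} 24 (1999), 383--413.
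\bibitem{LP} R. Lang and L. Postle, An improved bound for the linear arboricity conjecture, \emph{Combinatorica} 43 (2023), 547--569.
\bibitem{MR} C. McDiarmid and B. Reed, Linear arboricity of random regular graphs, \emph{Random Structures Algorithms} 1 (1990), 443--445.
\bibitem{NP} A. Nakayama and B. P\'eroche, Linear arboricity of digraphs, \emph{Networks} 17 (1987), 39--53.
\end{thebibliography}

\end{document}
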